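# The Lee–Yang theorem for O(N) ferromagnets, for every N

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lee–Yang theorem for classical N-vector ferromagnets with any number N of components, on any finite graph. For the isotropic model on general graphs this was known only for N ≤ 3. The theorem also covers |φ|⁴ spins, complex transverse fields, and the full Suzuki–Fisher range of anisotropies. The proof passes to Lorentzian signature and shows that the semigroup generated by the wave operator preserves real polynomials without zeros in the forward tube. As consequences, in any non-zero field and at every temperature, the pressure is analytic and correlations decay exponentially. We also extend the theorem to real N by means of powers of the determinant on symmetric matrices.

## 1. Introduction

Write vectors in $\mathbb R^N$ or $\mathbb C^N$ as $s=(s^0,s')$, where $s'$ has $N-1$ components. The dot product is always bilinear. Consider $n$ spins $s_1,\dots,s_n\in\mathbb R^N$ with partition function

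$$
Z(h_1,\dots,h_n)=\int \exp\Big(\sum_{j<k}\big(J_{jk}\,s_j^0s_k^0+s_j'\cdot B_{jk}s_k'\big)+\sum_j h_j\cdot s_j\Big)\prod_j d\mu_j(s_j). \tag{1}
$$

Here $J_{jk}=J_{kj}\ge0$, and the $B_{jk}$ are real $(N-1)\times(N-1)$ matrices. The *O(N) ferromagnet* is the case in which $B_{jk}=J_{jk}I$ and each $\mu_j$ is the uniform probability measure on the unit sphere. The Lee–Yang problem asks whether $Z(\eta_1e_0,\dots,\eta_ne_0)\ne0$ whenever all $\operatorname{Re}\eta_j>0$.

### Previous results

- The case $N=1$ is the theorem of Lee and Yang [LY].
- The cases $N=2,3$ go back to Asano [A], Suzuki and Fisher [SF], and Dunlop and Newman [DN]. For $N=3$ the proof takes a classical limit of quantum spins.
- Lieb and Sokal [LS] treated every $N$, with $B_{jk}=\operatorname{diag}(J^1_{jk},\dots,J^{N-1}_{jk})$, under the condition $J_{jk}\ge\sum_a|J^a_{jk}|$. This excludes the isotropic model when $N\ge3$. The natural Suzuki–Fisher condition is $J_{jk}\ge\max_a|J^a_{jk}|$; see [FR1, §2].
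- For isotropic models with $N\ge4$, Kozitsky treated hierarchical couplings [K1]. His 2026 preprint [K2] treats the nearest-neighbour chain for even $N$.

The isotropic problem for $N\ge4$ is Conjecture 9.2.27 in Simon's book [S], as quoted in [K2].

### New results

Call a non-zero positive $O(N)$-invariant measure $\mu$ on $\mathbb R^N$ *admissible* if $\int e^{a|s|^2}d\mu<\infty$ for all $a>0$, and

$$
\int e^{\eta s^0-b|s|^2}\,d\mu(s)\neq0\qquad\text{for all } b\ge0 \text{ and } \operatorname{Re}\eta\ne0 .
$$

Uniform measures on spheres are admissible, by (4) below. So are the measures $e^{-\lambda|s|^4-a|s|^2}ds$ with $\lambda>0$ and $a\in\mathbb R$, for every $N$ ([KM, Theorem 3.1]; see also [K2, §2.1]). Put

$$
\Omega_N=\{h\in\mathbb C^N:\ \operatorname{Re}h^0>|\operatorname{Im}h'|\}.
$$

**Theorem 1.** *Let $N,n\ge1$. Suppose that the $\mu_j$ are admissible and that $\|B_{jk}\|_{\rm op}\le J_{jk}$ for all $j<k$. Then $Z(h_1,\dots,h_n)\neq0$ whenever all $h_j\in\Omega_N$. In particular, the Lee–Yang theorem holds for the O(N) ferromagnet for every $N$.*

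Admissibility is stronger than the single-spin hypothesis of [LS], which involves only $b=0$. For spheres and for the $|\varphi|^4$ family this makes no difference.

**Corollary 2.** *Consider the O(N) ferromagnet, with any $N\ge1$.*

1. *On $\mathbb Z^d$, with translation-invariant summable couplings, the pressure is a real-analytic function of the uniform field $h\in\mathbb R^N\setminus\{0\}$.*
2. *Suppose $\sum_kJ_{jk}\le\bar J$ for all $j$, and let the field at every site be $\eta e_0$ with $\eta>0$. Then*
$$|\langle s_j^as_k^b\rangle-\langle s_j^a\rangle\langle s_k^b\rangle|\le Ce^{-c\operatorname{dist}(j,k)}.$$
*Distance is taken in the graph of non-zero couplings, and $C,c>0$ depend only on $N,\bar J,\eta$.*
3. *In zero field, every $X=\sum_j\lambda_js_j^0$ with $\lambda_j\ge0$ satisfies $\langle X^{2k}\rangle\le(2k-1)!!\,\langle X^2\rangle^k$.*

The number of components can also be made continuous. Let $\mathcal E$ be the set of real positive definite matrices $S=(S_{jk})_{0\le j,k\le n}$ with unit diagonal. For $N>n$, the Gram matrix of $n+1$ independent uniform unit vectors in $\mathbb R^N$ has density proportional to $(\det S)^{(N-n-2)/2}$ on $\mathcal E$.

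**Theorem 3.** *For every real $\alpha>-1$, all $J_{jk}\ge0$ and all $\operatorname{Re}\eta_j>0$,*

$$
\int_{\mathcal E}\exp\Big(\sum_{1\le j<k\le n}J_{jk}S_{jk}+\sum_{j=1}^n\eta_jS_{0j}\Big)(\det S)^\alpha\,dS\ \ne\ 0 .
$$

### The method

The framework has parallels in Faifman's work on Crofton formulas [F]. There, orthogonally invariant objects are studied in indefinite signature. They are pulled back from symmetric matrices by the Gram map, so that the dimension becomes the exponent in $|\det X|^s$. They are then moved between dimensions by restriction and projection.

Here the fields are placed in $\mathbb R^{1,N-1}$, and each bond acts along embedded copies of that space. Section 6 uses the Gram pull-back, the determinant family and a projection between dimensions. No theorem of [F] is needed.

The new ingredient is Theorem 5, on the wave operator. Acting with differential operators on zero-free functions is the method of Lieb and Sokal [LS]. Examining colliding roots is familiar from the backward heat flow in one variable, and it is used for stability in products of half-planes in [Gen].

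## 2. Stable polynomials

On $\mathbb R^m$ and $\mathbb C^m$ put $Q(x,y)=x^0y^0-x'\cdot y'$ and $Q(x)=Q(x,x)$. The forward cone and the forward tube are

$$
C_m=\{x\in\mathbb R^m:x^0>|x'|\},\qquad T_m=\mathbb R^m+iC_m .
$$

The linear map $h(z)=(-iz^0,z')$ takes $T_m$ onto $\Omega_m$, and $h(z)\cdot h(w)=-Q(z,w)$.

The form $Q$ is negative definite on the orthogonal complement of any $y\in C_m$. Since $Q(x+iy)=Q(x)-Q(y)+2iQ(x,y)$, it follows that

$$
Q(z)\notin[0,\infty)\qquad\text{for } z\in T_m. \tag{2}
$$

Let $\Gamma\subset\mathbb R^M$ be a non-empty open convex cone. A polynomial is *$\Gamma$-stable* if it has real coefficients and no zeros in $\mathbb R^M+i\Gamma$. By conjugation it also has no zeros in $\mathbb R^M-i\Gamma$. Hence it has only real roots on every real line with direction in $\Gamma$. A homogeneous $\Gamma$-stable polynomial does not vanish on $\pm\Gamma$.

We use Hurwitz's theorem repeatedly: on a connected open set, a locally uniform limit of zero-free holomorphic functions is zero-free or identically zero.

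A real homogeneous polynomial $p$ is *hyperbolic* with respect to $e$ if $p(e)\ne0$ and $\lambda\mapsto p(w+\lambda e)$ has only real roots for every real $w$. It is *strictly hyperbolic* if, in addition, these roots are simple whenever $w\notin\mathbb Re$. We need two classical results.

- **Gårding [G].** If $p$ is hyperbolic with respect to $e$, then the connected component $\Lambda(p,e)$ of $\{p\neq0\}$ containing $e$ is an open convex cone. Moreover, $p$ is hyperbolic with respect to every point of $\Lambda(p,e)$.
- **Nuij [Nu].** Fix $e$ and the degree. The strictly hyperbolic polynomials form an open subset of the real homogeneous polynomials, and every hyperbolic polynomial is a limit of strictly hyperbolic ones.

For a polynomial $P$ of degree $d$, let $P^{\rm top}$ be its homogeneous part of degree $d$. Its homogenization is $p(x,y)=y^dP(x/y)$, with $y\in\mathbb R$.

**Lemma 4.** *Let $e\in\Gamma$. A non-zero real polynomial $P$ is $\Gamma$-stable if and only if $P^{\rm top}$ has no zero in $\Gamma$ and $p$ is hyperbolic with respect to $(e,0)$.*

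*Proof.* Suppose $P$ is stable. Then so is $P^{\rm top}(z)=\lim_{\rho\to\infty}\rho^{-d}P(\rho z)$, and hence $P^{\rm top}$ has no zero in $\Gamma$. The polynomial $\lambda\mapsto p(x+\lambda e,y)$ is real-rooted. For $y\ne0$ this follows from the stability of $P$, and for $y=0$ from that of $P^{\rm top}$.

Conversely, the hypotheses put the connected set $\Gamma\times\{0\}$ inside $\Lambda(p,(e,0))$. By Gårding's theorem, $P(x+i\gamma)=p((x,1)+i(\gamma,0))\neq0$ for real $x$ and $\gamma\in\Gamma$. ∎

## 3. The wave semigroup preserves stability

Let $D_v$ denote the derivative in the direction $v$. For a linear map $L:\mathbb R^m\to\mathbb R^M$, define

$$
\Box_L=D_{Le_0}^2-\sum_{a=1}^{m-1}D_{Le_a}^2 .
$$

On a polynomial, $e^{-t\Box_L}$ is a finite sum. It does not change the top homogeneous part.

**Theorem 5.** *Suppose $L(C_m)\subset\overline\Gamma$. If $P$ is $\Gamma$-stable, then $e^{-t\Box_L}P$ is $\Gamma$-stable for every $t\ge0$.*

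The proof rests on the following inequality, which does not depend on $m$. Put

$$
e=Le_0,\qquad K_L=\{L(1,u):u\in\mathbb R^{m-1},\ |u|\le1\}.
$$

**Lemma 6.** *Suppose $K_L\subset\Gamma$. If $q$ is $\Gamma$-stable and homogeneous of degree $r\ge2$, then $(\Box_Lq)(e)/q(e)>0$.*

*Proof.* Let $f=(q\circ L)/q(e)$, a homogeneous polynomial on $\mathbb R^m$ with $f(e_0)=1$. Then $\partial_0^2f(e_0)=r(r-1)$. This settles the case $m=1$, so let $m\ge2$.

For a unit vector $u\in\mathbb R^{m-1}$, stability gives

$$
f(\lambda,u)=\prod_{l=1}^r(\lambda+\beta_l(u)),\qquad\beta_l(u)\in\mathbb R .
$$

If $\lambda$ is real and $|\lambda|\ge1$, then $L(\lambda,u)\in\pm\Gamma$, so $f(\lambda,u)\ne0$. Thus $|\beta_l(u)|<1$ for all $l$.

By homogeneity, $f(1,\sigma u)=\prod_l(1+\sigma\beta_l(u))$. Let $g=(\partial_af(e_0))_{1\le a\le m-1}$. Differentiating once at $\sigma=0$ gives $g\cdot u=\sum_l\beta_l(u)$. Since this holds for every unit vector $u$, we have $|g|<r$.

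Differentiating twice and applying Cauchy–Schwarz gives

$$
D_{(0,u)}^2f(e_0)=\Big(\sum_l\beta_l(u)\Big)^2-\sum_l\beta_l(u)^2\le\Big(1-\frac1r\Big)(g\cdot u)^2 .
$$

Summing over the coordinate vectors $u$, we obtain

$$
\sum_{a=1}^{m-1}\partial_a^2f(e_0)\le\Big(1-\frac1r\Big)|g|^2<r(r-1)=\partial_0^2f(e_0).\qquad∎
$$

*Proof of Theorem 5.* We may assume $d=\deg P\ge2$.

**Step 1: reduction to $K_L\subset\Gamma$.** Fix $\gamma\in\Gamma$ and let $L_\varepsilon x=Lx+\varepsilon x^0\gamma$. Then $K_{L_\varepsilon}\subset\overline\Gamma+\varepsilon\gamma\subset\Gamma$. As $\varepsilon\downarrow0$, the polynomials $e^{-t\Box_{L_\varepsilon}}P$ converge to the non-zero polynomial $e^{-t\Box_L}P$. By Hurwitz's theorem we may therefore assume $K_L\subset\Gamma$.

**Step 2: reduction to the strictly hyperbolic case.** Write $P_t=e^{-t\Box_L}P$. Its homogenization is

$$
p_t=e^{-ty^2\Box_L}p,\qquad\text{and}\qquad p_t(x,0)=p(x,0). \tag{3}
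$$

Hyperbolicity will always refer to $(e,0)$. By Lemma 4, it suffices to prove that every $p_t$ is hyperbolic.

Approximate $p$ by strictly hyperbolic polynomials $\tilde p$ of degree $d$. When $\tilde p$ is close to $p$, it has no zero on the compact connected set $K_L\times\{0\}$. Hence the open convex cone

$$
\tilde\Gamma=\{\gamma:(\gamma,0)\in\Lambda(\tilde p,(e,0))\}
$$

contains $K_L$. By Lemma 4, $\tilde p(\cdot,1)$ is $\tilde\Gamma$-stable.

If all the $\tilde p_t$ are hyperbolic, then so is their limit $p_t$, because $p_t(e,0)\neq0$. Replacing $(p,\Gamma)$ by $(\tilde p,\tilde\Gamma)$, we may assume that $p$ is strictly hyperbolic.

**Step 3: the first collision.** We claim that $p_t$ is strictly hyperbolic for all $t\ge0$. Suppose not. By openness there is a smallest $\tau>0$ at which this fails. By continuity $p_\tau$ is still hyperbolic. Lemma 4 then shows that $P_t$ is $\Gamma$-stable for $0\le t\le\tau$.

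The polynomial $p_\tau$ has a multiple root on some real line parallel to $(e,0)$ and different from $\mathbb R(e,0)$. By (3) and the strictness of $p$, this line does not lie in $\{y=0\}$. After scaling to $y=1$, we obtain $x\in\mathbb R^M$ such that $\lambda\mapsto P_\tau(x+\lambda e)$ has a multiple root at $0$.

Let $q$ be the lowest non-zero homogeneous part of $z\mapsto P_\tau(x+z)$, and let $r$ be its degree. Then

$$
q(z)=\lim_{\varepsilon\downarrow0}\varepsilon^{-r}P_\tau(x+\varepsilon z),
$$

so $q$ is $\Gamma$-stable. In particular $q(e)\ne0$. Hence $r$ is the multiplicity of the root above, and $r\ge2$.

**Step 4: just before the collision.** For $0<\varepsilon^2\le\tau$, the polynomial

$$
\varepsilon^{-r}P_{\tau-\varepsilon^2}(x+\varepsilon z)=e^{\Box_L}\big[\varepsilon^{-r}P_\tau(x+\varepsilon\,\cdot)\big](z)
$$

is $\Gamma$-stable. As $\varepsilon\downarrow0$ it converges to the non-zero polynomial $e^{\Box_L}q$, which is therefore $\Gamma$-stable. Consequently

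$$
(e^{\Box_L}q)(\lambda e)=q(e)\lambda^r+(\Box_Lq)(e)\lambda^{r-2}+\cdots
$$

has only real roots. There is no $\lambda^{r-1}$ term, so the sum of the squares of these roots is $-2(\Box_Lq)(e)/q(e)$. By Lemma 6 this number is negative, a contradiction. ∎

**Remark.** For $m\ge3$, Theorem 5 cannot be proved by iterating the operators $1-t\Box$, where $\Box=\Box_{\rm id}$. The polynomial $P(z)=Q(z+e_0)Q(z-e_0)$ is $C_m$-stable, but

$$\Box P=(4m+8)Q+4m-8$$

has non-real roots on $\mathbb Ce_0$. Hence $(1-t\Box)P$ is not stable for large $t$. By rescaling, there is no $t>0$ for which $1-t\Box$ preserves stability.

## 4. Proof of Theorem 1

We first recall a standard factorization (see [Ne]).

**Lemma 7.** *Let $\rho$ be a non-zero even positive measure on $\mathbb R$ with $\int e^{ax^2}d\rho<\infty$ for all $a>0$. Suppose $\int e^{\eta x}d\rho\ne0$ for $\operatorname{Re}\eta\neq0$. Then*

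$$
\int e^{\eta x}d\rho(x)=c\prod_{k\ge1}(1+\gamma_k\eta^2),\qquad c>0,\quad\gamma_k\ge0,\quad\sum_k\gamma_k<\infty .
$$

*Proof.* Write the integral as $f(\eta^2)$. The entire function $f$ has exponential type zero, non-negative Taylor coefficients, and only negative zeros. By Hadamard's theorem,

$$f(w)=ce^{\beta w}\prod_k(1+\gamma_kw)e^{-\gamma_kw}.$$

As $w\to+\infty$, the non-negative function $f'/f$ decreases to $\beta-\sum_k\gamma_k$. Thus $\sum_k\gamma_k\le\beta$, and type zero forces equality. ∎

For $\nu>0$ we have the Bessel product [W, §§15.25, 15.41]

$$
f_\nu(w):=\sum_{k\ge0}\frac{(w/4)^k}{k!\,(\nu/2)_k}=\prod_{k\ge1}\Big(1+\frac{w}{j_{\nu/2-1,k}^2}\Big), \tag{4}
$$

where $j_{\nu/2-1,k}$ are the positive zeros of the Bessel function of order $\nu/2-1$. The Laplace transform of the uniform probability measure on the unit sphere of $\mathbb R^N$ is $f_N(h\cdot h)$. Since $e^{-b|s|^2}$ is constant on a sphere, uniform measures on spheres are admissible.

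**Step 1: completing squares.** By the singular value decomposition, a real matrix of norm at most one is a finite convex combination of orthogonal matrices. Write $B_{jk}=J_{jk}\sum_l\theta_lO_l$ in this way, and let $R_l=1\oplus O_l$. Then

$$
J_{jk}s_j^0s_k^0+s_j'\cdot B_{jk}s_k'=\sum_l\frac{J_{jk}\theta_l}{2}\,|s_j+R_ls_k|^2-\frac{J_{jk}}2\big(|s_j|^2+|s_k|^2\big).
$$

Hence the interaction in (1) is a finite sum

$$
\sum_\omega t_\omega\,|s_{j(\omega)}+R_\omega s_{k(\omega)}|^2-\sum_jb_j|s_j|^2, \tag{5}
$$

where $t_\omega\ge0$, $b_j=\frac12\sum_{k\ne j}J_{jk}$, and each $R_\omega$ is orthogonal and fixes $e_0$.

Let $\Gamma=(C_N)^n$. Define $L_\omega:\mathbb R^N\to(\mathbb R^N)^n$ by placing $x$ in slot $j(\omega)$, $R_\omega^{\mathsf T}x$ in slot $k(\omega)$, and $0$ in the other slots. Then $L_\omega(C_N)\subset\overline\Gamma$.

**Step 2: uncoupled spins.** By admissibility, rotation invariance and Lemma 7,

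$$
F(z):=\prod_j\int e^{h(z_j)\cdot s-b_j|s|^2}d\mu_j(s)=\prod_jc_j\prod_{k\ge1}\big(1-\gamma_{jk}Q(z_j)\big).
$$

Let $F_\ell$ be the polynomial obtained by keeping only the factors with $k\le\ell$. It is $\Gamma$-stable by (2), and $F_\ell\to F$ locally uniformly. Since $\sum_k\gamma_{jk}<\infty$, for each $a>0$ there is $A_a$ such that

$$
|F_\ell(z)|\le A_ae^{a|z|^2}\qquad\text{for all }\ell\text{ and }z. \tag{6}
$$

**Step 3: switching on the interaction.** Let $G_\omega$ be independent standard Gaussian vectors in $\mathbb R^N$, and put

$$
\xi=\sum_\omega\sqrt{2t_\omega}\;L_\omega(iG_\omega^0,G_\omega')\in(\mathbb C^N)^n .
$$

For every polynomial $P$, the Gaussian moment formula gives

$$\mathbb E\,P(z+\xi)=\Big(\prod_\omega e^{-t_\omega\Box_{L_\omega}}\Big)P(z).$$

By Theorem 5, each polynomial $\mathbb E\,F_\ell(z+\xi)$ is $\Gamma$-stable. By (6) with $a$ small and dominated convergence, these polynomials converge locally uniformly to $\mathbb E\,F(z+\xi)$.

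To identify the limit, note that $h(iG^0,G')=G$. Therefore

$$
\sum_jh(\xi_j)\cdot s_j=\sum_\omega\sqrt{2t_\omega}\;G_\omega\cdot\big(s_{j(\omega)}+R_\omega s_{k(\omega)}\big).
$$

The exponential of this expression has expectation $\exp\sum_\omega t_\omega|s_{j(\omega)}+R_\omega s_{k(\omega)}|^2$. Fubini's theorem applies because each $\mu_j$ integrates every $e^{a|s|^2}$. Together with (5), this gives

$$
\mathbb E\,F(z+\xi)=Z(h(z_1),\dots,h(z_n))=:\widetilde Z(z).
$$

So the entire function $\widetilde Z$ is a locally uniform limit of $\Gamma$-stable polynomials, and $\widetilde Z(0)>0$. By Hurwitz's theorem it has no zero in $(T_N)^n$. Since $h(T_N)=\Omega_N$, Theorem 1 follows. ∎

## 5. Proof of Corollary 2

These deductions follow established lines: Yang and Lee for part 1, Penrose–Lebowitz [PL] and Fröhlich–Rodriguez [FR2] for part 2, and Newman [Ne] for part 3.

**Part 1.** For a box $\Lambda$, let $p_\Lambda(\eta)=|\Lambda|^{-1}\log Z_\Lambda(\eta e_0,\dots,\eta e_0)$. By Theorem 1 it extends holomorphically from $\eta>0$ to $\operatorname{Re}\eta>0$. We have $\operatorname{Re}p_\Lambda(\eta)\le\text{const}+|\eta|$, and $p_\Lambda(1)$ is bounded in $\Lambda$. Hence the family is locally bounded.

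The family converges for real $\eta$, by the standard existence theorem for the pressure. By Vitali's theorem the limit is holomorphic in the half-plane. By rotation invariance, the pressure in a field $h\neq0$ is the value of this function at $|h|$.

**Part 2.** Let $u(\eta)=\langle s_j^as_k^b\rangle-\langle s_j^a\rangle\langle s_k^b\rangle$. By Theorem 1 it is holomorphic in $\operatorname{Re}\eta>0$.

*A uniform bound.* Let $P$ be $\Gamma$-stable, $z\in\mathbb R^{Nn}+i\Gamma$ and $v\in\overline\Gamma$. All roots of $\lambda\mapsto P(z+\lambda v)$ lie in the open lower half-plane, so $\operatorname{Im}(D_vP/P)(z)\le0$. This inequality passes to the limit $\widetilde Z$. Taking $v$ supported in slot $j$, we obtain

$$
\operatorname{Im}\langle h(x)\cdot s_j\rangle\le0\qquad\text{for } x\in\overline{C_N}\text{ and all fields in }\Omega_N .
$$

Take $x=e_0$ or $x=e_0+e_a$ with $a\ge1$. Use the fields $h_l=\eta e_0+\delta_{lk}w$, on the connected domain $\operatorname{Re}\eta>|w^0|+|w'|$. The functions $(\eta,w)\mapsto\langle h(x)\cdot s_j\rangle$ take values in a fixed half-plane, and they have modulus at most $2$ at $(1,0)$. They are therefore locally bounded, uniformly over all systems and all $j,k$. Cauchy's estimate in $w$ now bounds $u$ uniformly on compact subsets of $\operatorname{Re}\eta>0$.

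*Large real fields.* We use Dobrushin's argument [D]. Given the other spins, the law $\pi_\zeta$ of $s_l$ has density proportional to $e^{\zeta\cdot s}$. Here $\zeta=\eta e_0+\sum_{l'}J_{ll'}s_{l'}$ lies in the ball of radius $\bar J$ about $\eta e_0$.

For a 1-Lipschitz function $f$, the gradient of $\pi_\zeta(f)$ in $\zeta$ is $\operatorname{Cov}(f,s)$. Its norm is at most $\pi_\zeta(|s-\pi_\zeta(s)|^2)$, which tends to $0$ as $|\zeta|\to\infty$. So there is $\eta_0=\eta_0(N,\bar J)>0$ such that, for $\eta\ge\eta_0$, the Wasserstein distance satisfies

$$W_1(\pi_\zeta,\pi_{\tilde\zeta})\le\frac{|\zeta-\tilde\zeta|}{2\bar J}$$

throughout that ball.

Condition the Gibbs measure on two different values of $s_k$. Choose a coupling of the two conditional measures that minimizes $\sum_la_l$, where $a_l=\mathbb E|s_l-\tilde s_l|\le2$. Resampling a site $l\ne k$ by an optimal coupling cannot decrease this sum. Hence $a_l\le\frac12\max_{l'\sim l}a_{l'}$ for $l\neq k$. Iterating gives

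$$|u(\eta)|\le2^{1-\operatorname{dist}(j,k)}\qquad\text{for }\eta\ge\eta_0 .$$

*Interpolation.* Fix $\eta>0$. Take a disc, relatively compact in the right half-plane, that contains $\eta$ and $I=[\eta_0,\eta_0+1]$. On this disc $|u|\le A$ by the uniform bound. The two-constants theorem gives

$$|u(\eta)|\le A^{1-\theta}\big(2^{1-\operatorname{dist}(j,k)}\big)^\theta,$$

where $\theta>0$ is the harmonic measure of $I$ in the slit disc, seen from $\eta$. (If $\eta\in I$, take $\theta=1$.)

**Part 3.** By Theorem 1, $\langle e^{\eta X}\rangle\ne0$ for $\operatorname{Re}\eta>0$ if all $\lambda_j>0$. Hurwitz's theorem extends this to $\lambda_j\ge0$. The law of $X$ is even, so Lemma 7 gives

$$\langle e^{\eta X}\rangle=\prod_k(1+\gamma_k\eta^2),\qquad\sum_k\gamma_k=\tfrac12\langle X^2\rangle .$$

This product is dominated coefficientwise by $\exp(\eta^2\langle X^2\rangle/2)$. ∎

## 6. Real dimension: proof of Theorem 3

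Put $\nu=2\alpha+n+2$, so that $\nu>n$. Let $Z_\nu(J,\eta)$ be the integral in Theorem 3 divided by $\int_{\mathcal E}(\det S)^\alpha dS$. For vectors $h_1,\dots,h_n$, write $H(h)=(h_j\cdot h_k)_{j,k}$ for their Gram matrix.

### Projecting to dimension n

**Lemma 8.** *If $h_1,\dots,h_n\in\Omega_{n+1}$, then there are $\tilde h_1,\dots,\tilde h_n\in\Omega_n$ with $H(\tilde h)=H(h)$.*

*Proof.* We prove the equivalent statement for $z_1,\dots,z_n\in T_{n+1}$ and the form $Q$. Choose $w=a+ib\ne0$, with $a,b$ real, such that $Q(z_j,w)=0$ for all $j$. After multiplying $w$ by a scalar, $Q(w)$ is real and non-positive. That is, $Q(a,b)=0$ and $Q(a)\le Q(b)$.

We claim that $Q(a)<0$. Otherwise $Q$ is positive semidefinite on the span of $a$ and $b$, which must then be a line. This line is $Q$-orthogonal to $\operatorname{Im}z_1\in C_{n+1}$, so $Q$ is negative definite on it, a contradiction.

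Normalize $Q(a)=-1$, and let $U$ be the $Q$-orthogonal complement of $a$. Then $(U,Q,U\cap C_{n+1})$ is isomorphic to $(\mathbb R^n,Q,C_n)$. Moreover $b\in U$ and $Q(b)\ge-1$.

Write $z_j=u_j+c_ja$ with $u_j\in U\otimes\mathbb C$. The relation $Q(z_j,w)=0$ gives $c_j=iQ(u_j,b)$. Therefore

$$
Q(z_j,z_k)=Q(u_j,u_k)+Q(u_j,b)Q(u_k,b)=Q(Ru_j,Ru_k),
$$

where $R:U\to U$ is the real linear map

$$
Ru=u+\kappa\,Q(u,b)\,b,\qquad\kappa=\frac1{1+\sqrt{1+Q(b)}} .
$$

Here we used $2\kappa+\kappa^2Q(b)=1$.

It remains to check the imaginary parts. If $y$ lies in the forward cone, $Q(\tilde y)>0$ and $Q(y,\tilde y)>0$, then $\tilde y$ lies in the forward cone too. For $y_j=\operatorname{Im}u_j$ we have

$$Q(y_j,\operatorname{Im}z_j)=Q(y_j)\ge Q(\operatorname{Im}z_j)>0,$$

so $y_j\in C_{n+1}$. Next, $Q(Ry_j)\ge Q(y_j)$ and $Q(Ry_j,y_j)\ge Q(y_j)$. Hence $\operatorname{Im}(Ru_j)=Ry_j\in U\cap C_{n+1}$. ∎

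### The semigroup on symmetric matrices

Let $\mathcal S$ be the set of real polynomials $F$ on symmetric $n\times n$ matrices such that $F(H(h))\ne0$ for all $h\in(\Omega_n)^n$. Gram matrices of $n$ vectors in $\mathbb R^n$ fill a set with non-empty interior, so $F\ne0$ implies $F\circ H\ne0$. By Hurwitz's theorem, $\mathcal S\cup\{0\}$ is closed under limits of bounded degree.

Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\mathbb R^n$. For $v\in[0,\infty)^n$, put $E_j=v\epsilon_j^{\mathsf T}+\epsilon_jv^{\mathsf T}$ and

$$
A_v^{(\nu)}=\sum_{j,k}H_{jk}D_{E_j}D_{E_k}+2\nu\,D_{vv^{\mathsf T}} .
$$

For an integer $m$ and $h_j\in\mathbb C^m$, the chain rule gives

$$
(A^{(m)}_vF)(H(h))=\Delta_\zeta\,F\big(H(h_1+v_1\zeta,\dots,h_n+v_n\zeta)\big)\Big|_{\zeta=0},\qquad\zeta\in\mathbb R^m. \tag{7}
$$

Two semigroups preserve $\mathcal S$.

- The first is $e^{tA_v^{(n)}}$. After the substitution $h_j=h(z_j)$, the operator in (7) becomes $-\Box_L$ with $Lx=(v_1x,\dots,v_nx)$. So Theorem 5 applies.
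- The second is $e^{tD_{vv^{\mathsf T}}}$, which is translation by $tvv^{\mathsf T}$. The matrix $H(h)+tvv^{\mathsf T}$ is the Gram matrix of the vectors $(h_j,\sqrt t\,v_j)\in\Omega_{n+1}$. So Lemma 8 applies.

Now $A_v^{(\nu)}=A_v^{(n)}+2(\nu-n)D_{vv^{\mathsf T}}$, and $\nu>n$. Define

$$
\mathcal L_\nu=\frac12\sum_{j<k}J_{jk}\,A^{(\nu)}_{\epsilon_j+\epsilon_k}.
$$

All these operators act on the finite-dimensional spaces of polynomials of bounded degree. By the Lie product formula, the invertible operator $e^{\mathcal L_\nu}$ preserves $\mathcal S$.

### Identifying the integral

Let $\Phi_\nu(H)=\prod_jf_\nu(H_{jj})$. We claim that

$$
(e^{\mathcal L_\nu}\Phi_\nu)(\eta\eta^{\mathsf T})=e^{\sum_{j<k}J_{jk}}\,Z_\nu(J,\eta) \tag{8}
$$

as formal power series in $(J,\eta)$.

First, every coefficient on the left is a rational function of $\nu$. Indeed, $\mathcal L_\nu$ is linear in $J$, affine in $\nu$, and lowers the degree in $H$ by one.

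For the right side, let $W$ be a Wishart matrix of size $n+1$, with density proportional to $(\det W)^{\alpha}e^{-\operatorname{tr}W/2}$ (see [M, Ch. 3]). Its moment generating function is $\det(I-2X)^{-\nu/2}$, so its moments are polynomials in $\nu$.

Substituting $W_{jk}=\sqrt{W_{jj}W_{kk}}\,S_{jk}$ factorizes the density. The $W_{jj}$ are independent $\chi^2_\nu$ variables, and $S$ is independent of them with density proportional to $(\det S)^\alpha$.

Consider a monomial in the off-diagonal entries of $S$ in which the index $j$ occurs $d_j$ times. If some $d_j$ is odd, its mean is zero by sign symmetry. Otherwise its mean is the corresponding moment of $W$ divided by $\prod_j\mathbb E\,W_{jj}^{d_j/2}$. So the coefficients on the right of (8) are rational in $\nu$ as well.

It therefore suffices to check (8) for integers $\nu=N>n$. In that case $S$ is the Gram matrix of independent uniform unit vectors $s_0,\dots,s_n\in\mathbb R^N$. By rotation invariance we may fix $s_0=e_0$. Also

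$$\Phi_N(H(h))=\mathbb E\,e^{\sum_{j\ge1}h_j\cdot s_j}.$$

By (7), each application of $\mathcal L_N$ multiplies the integrand by

$$\frac12\sum_{j<k}J_{jk}|s_j+s_k|^2=\sum_{j<k}J_{jk}(1+s_j\cdot s_k).$$

Taking $h_j=\eta_je_0$ proves (8).

### Conclusion

Let $\Phi_{\nu,\ell}$ be obtained from $\Phi_\nu$ by keeping the first $\ell$ factors of each product (4). By (2), $\Phi_{\nu,\ell}\in\mathcal S$. Since $\eta\eta^{\mathsf T}=H(\eta_1e_0,\dots,\eta_ne_0)$, the polynomial

$$\eta\mapsto(e^{\mathcal L_\nu}\Phi_{\nu,\ell})(\eta\eta^{\mathsf T})$$

has no zeros when all $\operatorname{Re}\eta_j>0$.

The Taylor coefficients of $\Phi_{\nu,\ell}$ are non-negative and increase to those of $\Phi_\nu$. The operator $\mathcal L_\nu$ preserves non-negativity of coefficients. By monotone convergence and (8), the coefficients of these polynomials in $\eta$ increase to those of the entire function $e^{\sum J_{jk}}Z_\nu(J,\cdot)$. The convergence is therefore locally uniform. Since $Z_\nu(J,0)>0$, Hurwitz's theorem completes the proof. ∎

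Theorems 1 and 3 together cover $\nu\in\{1,\dots,n\}\cup(n,\infty)$. We make no claim about the analytic continuation to non-integer $\nu<n$.
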